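\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fptas}{\mathsf{FPTAS}}
\newcommand{\bc}{\mathsf{b}}
\newcommand{\free}{\mathrm{free}}
\newcommand{\even}{\mathrm{even}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\title{Approximate Counting at Every Activity\\ for the Hard-Core Model in 2-Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The hard-core model on $\Z^2$ is believed to undergo a phase transition at activity
$\lambda_c(\Z^2)\approx 3.796$. Deterministic polynomial-time approximation of its
partition function on the $n\times n$ grid is known for $\lambda<2.538$ and, with
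suitable boundary conditions, for very large $\lambda$. Vera, Vigoda and Yang showed
that the self-avoiding walk method behind the first bound cannot pass $3.4$.
We give an $\fptas$ for the grid at every activity, including the critical one, with
free, even, odd or periodic boundary conditions. The degree of the polynomial does not
depend on $\lambda$, and the algorithm also approximates every correlation function.
As a consequence, weak spatial mixing on $\Z^2$ can be certified whenever it holds, in
time polynomial in the correlation length. The algorithm is a tensor renormalization
scheme. Its analysis combines reflection positivity with bounds on the bulk, wall and
corner terms of the free energy that hold at all activities.
\end{abstract}

\section{Introduction}

In the hard-core model on a finite graph, each independent set $\sigma$ has weight
$\lambda^{|\sigma|}$, where $\lambda>0$ is the activity. The partition function $Z$ is
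the total weight, and the Gibbs measure chooses $\sigma$ with probability
$\lambda^{|\sigma|}/Z$. On $\Z^2$ the model has a phase transition. Let $p_L^\even$ and
$p_L^\odd$ be the probabilities that the origin is unoccupied when the even,
respectively odd, vertices on the boundary of $[-L,L]^2$ are occupied. The
infinite-volume Gibbs measure is unique exactly when
\[
\delta_L=p_L^\odd-p_L^\even
\]
tends to $0$. Numerical work places the transition at $\lambda_c(\Z^2)\approx3.796$
\cite{BET}. Two questions have driven the rigorous study of the model. How far can the
uniqueness region be established? For which $\lambda$ can $Z$ be approximated
efficiently?

Weitz \cite{Weitz} treated both questions at once. He proved strong spatial mixing (SSM)
on a tree of self-avoiding walks, and deduced uniqueness and a deterministic fully
polynomial-time approximation scheme ($\fptas$) for $\lambda<27/16$. The range was
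extended to $2.388$ by Restrepo et al.~\cite{RSTVY}, to $2.48$ by Vera, Vigoda and Yang
\cite{VVY}, and to $2.538$ by Sinclair et al.~\cite{SSSY}. Zero-freeness was recently
proved in the same range \cite{CSS}. This method cannot reach the conjectured threshold,
because SSM fails on the self-avoiding walk tree of $\Z^2$ for every $\lambda>3.4$
\cite{VVY}.

On the other side, there are multiple Gibbs measures for $\lambda>5.3506$ \cite{BCGRT}.
Contour methods give an $\fptas$ for sufficiently large $\lambda$ under suitable boundary
conditions \cite{HPR,CHP}. For the weaker problem of computing the free energy per site,
polynomial-time algorithms were given under SSM \cite{GK} and for $\lambda>468$
\cite{ABMP}. On general planar graphs a randomized scheme is known for small $\lambda$
\cite{GZ}. Exact evaluation on the $n\times n$ grid by transfer matrices takes time
exponential in $n$ \cite{CW}. None of the approximation methods applies near the critical
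point, where correlations do not decay exponentially.

Our first result is that the phase transition is no obstacle to counting on the grid.
Let $Z_n^\bc$ be the partition function of the box $\{0,\dots,n\}^2$ with boundary
condition $\bc\in\{\free,\even,\odd,\per\}$; see Section~\ref{sec:prelim}. In particular
$Z_{n+1}^\free$ is the partition function of the $n\times n$ grid graph. For the other
three boundary conditions we always take $n$ even.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm with the following guarantee. Its input consists of
$n$, $\bc$, rationals $\lambda>0$ and $\eps\in(0,1)$, and a rational-valued function
$f_v:\{0,1\}\to[-1,1]$ for each vertex $v$ not fixed by the boundary condition. It
outputs a number within $\eps Z_n^\bc$ of
\[
\mathcal S=\sum_\sigma\lambda^{|\sigma|}\prod_v f_v(\sigma_v).
\]
Its running time is polynomial in $n$, $1/\eps$, $\lambda+1/\lambda$ and the length of
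the input.
\end{theorem}

Taking $f_v\equiv1$ gives an $\fptas$ for $Z_n^\bc$ at every activity. Other choices give
the probability of any prescribed pattern, on any set of vertices, to within an additive
error $\eps$.

Our second result concerns the first question. We say that weak spatial mixing (WSM)
holds at $\lambda$ if, for some $\xi\ge1$, we have $\delta_L\le e^{-L/\xi}$ for all
$L\geq1$. The least such $\xi$ is the correlation length.

\begin{theorem}\label{thm:cert}
There is a deterministic algorithm which, given a rational $\lambda^*\ge1$, halts if and
only if WSM holds on $\Z^2$ at every $\lambda\in[1,\lambda^*]$. In that case the supremum
$\xi^*$ of the correlation lengths on this interval is finite, and the running time is
polynomial in $\xi^*$, $\lambda^*$ and the length of the input.
\end{theorem}

Thus there is a method for lower bounding $\lambda_c(\Z^2)$ that has no barrier below the
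true WSM threshold and costs only a polynomial in the correlation length. Finite-size
criteria for mixing are classical \cite{DS}, but checking them by transfer matrices costs
an exponential in the correlation length. Our exponents are large, and we do not claim a
new numerical bound on $\lambda_c(\Z^2)$. Also, unlike Weitz's algorithm, ours does not
give a small relative error on arbitrary subgraphs of the grid.

The algorithm is a version of the tensor renormalization group of Levin and Nave
\cite{LN}, close to that of Xie et al.~\cite{Xie}. It repeatedly merges $2\times2$ blocks
and compresses their sides to subspaces of polynomial dimension. Such schemes are
standard in numerical physics, and rigorous versions are known near the high-temperature
fixed point \cite{KR,EKR}. We measure errors in norms derived from the chessboard
estimate \cite{FILS}. If the free energy of a block equals its bulk and wall terms up to
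an additive constant, then both the errors and the effective ranks grow by only a
constant factor per level.

Corrections of constant order are what conformal field theory predicts at a critical
point \cite{BCN}. We prove such bounds at all activities by exchanging two configurations
on their components of disagreement, an idea of van den Berg \cite{Berg}; Zhao
\cite{Zhao} uses a related exchange on double covers. Near a wall we also need to bound
the number of long interfaces under arbitrary boundary conditions. That argument starts
from a comparison with symmetric domains, as in \cite{BD,DT}.

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:fs} proves the finite-size
bounds, apart from a crossing estimate that is postponed to Section~\ref{sec:cross}.
Section~\ref{sec:norms} introduces the norms. Theorems~\ref{thm:main} and~\ref{thm:cert}
are proved in Sections~\ref{sec:alg} and~\ref{sec:cert}.

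\section{Preliminaries}\label{sec:prelim}

Throughout, $Q=\lambda+1/\lambda\ge2$. Constants called absolute, and those hidden in
$O(\cdot)$, are effective and do not depend on $\lambda$.

\subsection{Boxes, tori and strips}

A vertex $(x,y)$ is even or odd according to the parity of $x+y$. The \emph{free pattern}
occupies no vertex, the \emph{even pattern} occupies exactly the even vertices, and the
\emph{odd pattern} exactly the odd ones. For $\bc\ne\per$, we define $Z_n^\bc$ by fixing
the four sides of $\{0,\dots,n\}^2$, called \emph{walls}, to the pattern $\bc$. Fixed
vertices carry no activity. We write $Z(L,M)$ for the partition function of the
$L\times M$ torus, and $Z_n^\per=Z(n,n)$.

For even $\ell$, let $Z^\bc(w,\ell)$ be the partition function of the cylinder
$(\Z/\ell\Z)\times\{0,\dots,w\}$ whose rows $0$ and $w$ are walls with pattern $\bc$.
It has the form $\Tr(MM^T)^{\ell/2}$ for a transfer matrix $M$, so the limit
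\[
g(w)=\lim_{\ell\to\infty}\frac1\ell\log Z^\bc(w,\ell)
\]
exists. A unit shift shows that the even and odd patterns give the same $g$.

Deleting a vertex changes a partition function by a factor of at most $1+\lambda$. The
usual tiling argument therefore shows that $(Z_n^\bc)^{1/n^2}$ and $e^{g(w)/w}$ converge
to a common limit $\kappa\in[1,1+\lambda]$.

\subsection{Signs and disagreements}

Give a vertex the sign $+$ if it is even and occupied, or odd and unoccupied. Otherwise
give it the sign $-$. Paths, cycles and clusters always use nearest-neighbor adjacency.
We use three standard facts about bipartite graphs; see \cite{Berg,BS}.
\begin{enumerate}
\item[(S1)] In terms of signs, the Gibbs measure on a finite set satisfies the FKG
inequality. It is stochastically increasing in the signs prescribed on the neighbors of
the set. Constraints are imposed only on edges that meet the set.
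\item[(S2)] A lattice isometry that exchanges even and odd vertices preserves the model
and reverses all signs.
\item[(S3)] Let $\sigma,\sigma'$ be independent sets. Each connected component of the set
where they disagree is all $+$ in one of them and all $-$ in the other. Exchanging
$\sigma$ and $\sigma'$ on such a component gives two independent sets with the same total
size.
\end{enumerate}
By (S1), the even and odd patterns are the extremal boundary conditions. Hence our
definition of WSM agrees with the usual one for general boundary sets \cite{VVY}.

\section{Finite-Size Bounds}\label{sec:fs}

\subsection{Tori}

\begin{lemma}\label{lem:torus}
For even $L,M$ with $4\le L\le M$, we have
$\kappa^{LM}\le Z(L,M)\le16^{M/L}\kappa^{LM}$.
\end{lemma}

\begin{proof}
The number $Z(L,M)$ is the trace of the $M$th power of a symmetric matrix. So
$Z(L,M)^{1/LM}$ is nonincreasing in even $M$, and likewise in even $L$. This gives the
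lower bound and reduces the upper bound to the case $M=L$.

Identify $\Z^2$ with the Gaussian integers and put $\Gamma_k=(1+i)^kL\Z^2$. Let $Z_k$ be
the partition function of the bipartite torus $\Z^2/\Gamma_k$. We claim that
\begin{equation}\label{eq:double}
Z_k^2\le16\,Z_{k+1}.
\end{equation}
Since $Z_{2k}=Z(2^kL,2^kL)$, this gives
$Z_0/16\le(Z_{2k}/16)^{1/4^k}\to\kappa^{L^2}$, as required.

Every oriented cycle in $\Z^2/\Gamma_k$ has a homology class $(x,y)\in\Gamma_k$. Let
$E^\pm$ be the event that there is no $\pm$ cycle of nonzero class. Let $A_1$ be the
event that some $+$ cycle has a class with $x>0,y\ge0$. Let $A_2$ be the event that some
$+$ cycle has a class with $x\le0,y>0$. Rotation by $\pi/2$ about the origin gives
$\Pr(A_1)=\Pr(A_2)$, and (S2) gives $\Pr(E^+)=\Pr(E^-)$.

We have $E^+=A_1^c\cap A_2^c$. On $A_1\cap A_2$ there are two $+$ cycles with linearly
independent classes, and every cycle of nonzero class meets one of them. Thus
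$A_1\cap A_2\subset E^-$. By the FKG inequality,
\[
\Pr(E^-)\ge\max\{\Pr(A_1),\,1-\Pr(A_1)\}^2\ge1/4 .
\]

Now take $\sigma,\sigma'\in E^-$, with disagreement set $\Delta$. By (S3), no cycle in
$\Delta$ has nonzero class. So each component of $\Delta$ lifts to two separate copies in
the double cover $\Z^2/\Gamma_{k+1}$. Order the two copies by a rule depending only on
$\Delta$. Put $\sigma$ on the first copy, $\sigma'$ on the second, and the common value
over each vertex outside $\Delta$. The result is an independent set of size
$|\sigma|+|\sigma'|$, and it determines $(\sigma,\sigma')$. Hence
$(Z_k/4)^2\le Z_{k+1}$, which is \eqref{eq:double}.
\end{proof}

\subsection{Strips}

A strip has no rotational symmetry, so here the exchange needs the following estimate.
It is proved in Section~\ref{sec:cross}.

\begin{lemma}\label{lem:cross}
There are absolute constants $C_0$ and $h_0$, with $h_0$ a power of two, such that the
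following holds. Let $h\ge h_0$ be a power of two, let $r,s\ge20h$, and let $\ell\ge40h$
be a multiple of $h$. Consider the cylinder of circumference $\ell$ with walls on rows
$-r$ and $s$, both with the free pattern or both with the even pattern. With probability
at least $e^{-C_0\ell/h}$, no $-$ path within rows $0,\dots,4h$ joins row $0$ to row $4h$.
\end{lemma}

\begin{lemma}\label{lem:strip}
There are absolute constants $C_1,w_0$, and a number $\beta$ depending on $\lambda$ and
the pattern, such that
\[
|g(w)-w\log\kappa-2\log\beta|\le C_1/w\qquad\text{for all }w\ge w_0 .
\]
Moreover, $Q^{-O(1)}\le\beta\le Q^{O(1)}$.
\end{lemma}

\begin{proof}
Let $m=\min(r,s,r',s')\ge20h_0$, and let $h$ be the largest power of two with $20h\le m$.
Let $\sigma$ be a configuration on the cylinder with walls $-r,s$, and let $\sigma'$ be
one on the cylinder with walls $-r',s'$. Suppose both satisfy the event in
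Lemma~\ref{lem:cross}. By (S3), no path of disagreements crosses the band of rows
$0,\dots,4h$.

Exchange $\sigma$ and $\sigma'$ on all rows above the band. Exchange them also on those
components of disagreement within the band that meet row $4h$. This leaves row $0$
unchanged and exchanges all of row $4h$. We obtain configurations on the cylinders with
walls $-r,s'$ and $-r',s$. The map preserves the product of the weights. It is injective,
because it preserves the disagreement set in the band. Letting $\ell\to\infty$, and then
repeating the argument with $s$ and $s'$ interchanged, we get
\[
|g(r+s)+g(r'+s')-g(r+s')-g(r'+s)|\le2C_0/h\le80C_0/m .
\]

Let $w'\ge w\ge w_0:=40h_0$ and $t\ge1$. Choose $r=\lceil w/2\rceil$,
$s=\lfloor w/2\rfloor$, $r'=w'-s$ and $s'=s+t$. With $C_1=240C_0$, this gives
\[
\bigl|\,[g(w+t)-g(w)]-[g(w'+t)-g(w')]\,\bigr|\le C_1/w .
\]
Average over $w'=w+it$ for $0\le i<N$, and let $N\to\infty$. The second bracket averages
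to $t\log\kappa$, so
\[
|g(w+t)-g(w)-t\log\kappa|\le C_1/w .
\]
Thus $g(w)-w\log\kappa$ converges at the stated rate, and we call its limit $2\log\beta$.
The bounds on $\beta$ follow by taking $w=w_0$, since $0\le g(w_0)\le w_0\log(1+\lambda)$.
\end{proof}

\subsection{Boxes}

We also need to know that the corners of a box do not make its partition function small.

\begin{lemma}\label{lem:box}
For $\bc\ne\per$ and $n\ge2w_0$, we have
$Z_n^\bc\ge Q^{-O(1)}\kappa^{n^2}\beta^{4n}$.
\end{lemma}

\begin{proof}
First let $n=2w$. Fix the center $(w,w)$ to the value of the pattern there. The two
diagonals cut the box into four triangles, and each edge lies in exactly one of them. The
four triangles, together with their fixed vertices, are congruent. Each triangle has
$w-1$ unfixed vertices on each slanted side, which we list from the base to the apex.

Let $D(\tau,\tau')$ be the partition function of one triangle when its slanted sides
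carry $\tau$ and $\tau'$, with activity $\lambda^{1/2}$ on these sides. The matrix $D$ is
symmetric, and
\[
Z_n^\bc\ge\min(1,\lambda)\Tr D^4\ge\min(1,\lambda)\,\|D\|_\op^4 .
\]

The zigzag through $(0,0),(w,w),(2w,0),\dots$ cuts the strip of width $w$ into copies of
the same triangle, pointing alternately up and down. The maps between these copies
preserve parity, so the fixed vertices agree. Therefore
$Z^\bc(w,2wk)=\Tr(D\Pi)^{2k}$, where the permutation matrix $\Pi$ reverses the list of
vertices. It follows that $e^{2wg(w)}\le\|D\|_\op^2$. By Lemma~\ref{lem:strip},
\[
\|D\|_\op^4\ge e^{4wg(w)}\ge e^{-4C_1}\kappa^{n^2}\beta^{4n}.
\]

Now let $n=2w-1$, so that $\bc=\free$. The unfixed vertices of the bottom triangle form
the trapezoid $\{1\le y\le w-1,\ y\le x\le n-y\}$. With $D$ defined as before,
$Z_n^\free=\Tr D^4$. Upright and inverted copies of this trapezoid tile rows
$1,\dots,w-1$ with period $2w-2$. Hence
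\[
Z_n^\free\ge e^{(4w-4)g(w)}\ge e^{-4C_1}\kappa^{n^2-1}\beta^{4n-4}. \qedhere
\]
\end{proof}

\section{Norms for Tensor Networks}\label{sec:norms}

A \emph{tensor} is a real array with four indices, or \emph{legs}, labeled $W,E,N,S$.
A leg of dimension one is \emph{trivial}. We write $\|X\|_F$ for the Euclidean norm of
the entries.

The tensor $[X|Y]$ is obtained by contracting the $E$ leg of $X$ with the $W$ leg of $Y$.
Its $N$ leg is the product of the two $N$ legs, and similarly for $S$. Placing $X$ above
$Y$ defines $[X/Y]$ in the same way. Let $H_EX$ be $X$ glued along its $E$ leg to its own
mirror image, and define $H_W,H_N,H_S$ likewise.

View $X$ as a matrix $M$ whose rows are indexed by the $E$ leg, and put $G_E(X)=MM^T$.
The entries of $H_EX$ are those of $M^TM$. Hence
\begin{equation}\label{eq:gram}
\|H_EX\|_F=\|G_E(X)\|_F\le\|M\|_\op\|X\|_F\le\|X\|_F^2 .
\end{equation}

\subsection{Chessboard norms}

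For even $k,l$, consider the toroidal array with $k$ columns and $l$ rows of copies of
$X$, in which each copy is the mirror image of its neighbors. Let $\|X\|_{k,l}$ be the
$kl$th root of its contraction. Directly from the definition,
\begin{equation}\label{eq:H}
\|H_EX\|_{k,l}=\|X\|_{2k,l}^2,\qquad\|H_SX\|_{k,l}=\|X\|_{k,2l}^2 .
\end{equation}
The next lemma is the chessboard estimate \cite{FILS} in this setting.

\begin{lemma}\label{lem:chess}
The function $\|\cdot\|_{k,l}$ is a seminorm. It is nonincreasing in $k$ and $l$, and is
at most $\|\cdot\|_F$. The contraction of any toroidal $k\times l$ array $(X_{ij})$ has
absolute value at most $\prod_{i,j}\|X_{ij}\|_{k,l}$. Moreover,
\[
\|[X|Y]\|_{k,l}\le\|X\|_{2k,l}\|Y\|_{2k,l},\qquad
\|[X/Y]\|_{k,l}\le\|X\|_{k,2l}\|Y\|_{k,2l}.
\]
\end{lemma}

\begin{proof}
Contract the vertical bonds in column $i$ to obtain a matrix $M_i$. H\"older's inequality
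for Schatten norms gives
\[
|\Tr M_1\cdots M_k|\le\prod_i\bigl(\Tr(M_iM_i^T)^{k/2}\bigr)^{1/k}.
\]
Each trace on the right is the contraction of the array in which one column alternates
with its mirror image. Applying the same inequality to the rows of these arrays proves
the bound for $(X_{ij})$. The two gluing inequalities are special cases. The triangle
inequality follows by expanding the array for $X+Y$.

The same representation shows that $\|X\|_{k,l}^l$ is the Schatten $k$-norm of a matrix
that does not depend on $k$. This proves nonnegativity and monotonicity in $k$, and $l$
is symmetric. Finally, $\|X\|_{2,2}$ is the Schatten $4$-norm of $X$ viewed as a matrix
from $(W,E)$ to $(N,S)$, so it is at most $\|X\|_F$.
\end{proof}

We allow $k$ or $l$ to be $\infty$ by taking decreasing limits. If all legs of $X$ are
trivial, every one of these norms equals $|X|$.

\begin{lemma}\label{lem:trunc}
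Suppose an orthogonal projection $P_i$ is chosen on each leg $i$ of $Y$, such that
$(I-P_i)Y$, viewed as a matrix with rows indexed by leg $i$, has operator norm at most
$2\chi^{-1/2}\|Y\|_F$. Then
\[
\|Y-P_1P_2P_3P_4Y\|_{4,4}\le6\chi^{-1/4}\|Y\|_F .
\]
\end{lemma}

\begin{proof}
The difference is the sum of the four tensors $R_i=P_1\cdots P_{i-1}(I-P_i)Y$. Each $R_i$
has Euclidean norm at most $\|Y\|_F$ and satisfies the same operator norm bound on leg
$i$. If, say, leg $i$ is $E$, then \eqref{eq:H} and \eqref{eq:gram} give
\[
\|R_i\|_{4,4}^2=\|H_ER_i\|_{2,4}\le\|H_ER_i\|_F\le2\chi^{-1/2}\|Y\|_F^2 . \qedhere
\]
\end{proof}

\subsection{Corner functionals}

To use Lemma~\ref{lem:trunc} we must keep Euclidean norms polynomially bounded. The
trivial estimate raises them to the fourth power at each level. We avoid this by tracking
each corner separately. Define
\[
\phi_{NW}(X)=\|H_SH_EX\|_F^{1/4}=\|H_EH_SX\|_F^{1/4}.
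\]
For each other corner $c$, define $\phi_c$ by reflecting in the two sides that do not
contain $c$. By \eqref{eq:gram} and \eqref{eq:H},
\begin{equation}\label{eq:sandwich}
\|X\|_{4,4}\le\phi_c(X)\le\|X\|_F .
\end{equation}

\begin{lemma}\label{lem:corner}
Let $Y$ be obtained by gluing $X_1,X_2,X_3,X_4$ in positions $NW,NE,SW,SE$. Then:
\begin{enumerate}
\item[(a)] $\|Y\|_F\le\phi_{NW}(X_1)\,\phi_{NE}(X_2)\,\phi_{SW}(X_3)\,\phi_{SE}(X_4)$.
\item[(b)] $\phi_{NW}(Y)\le
\phi_{NW}(X_1)\,\|X_2\|_{\infty,4}\,\|X_4\|_{\infty,4}\,\|X_3\|_{4,\infty}$,
and symmetrically for the other corners.
\item[(c)] An orthogonal projection on one leg of a tensor does not increase any $\phi_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By the Cauchy--Schwarz inequality and \eqref{eq:gram},
\[
\|[U|V]\|_F^2=\Tr\bigl(G_E(U)G_W(V)\bigr)\le\|H_EU\|_F\|H_WV\|_F .
\]
Apply this to the two columns of $Y$. Then apply its vertical version to
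$[H_EX_1/H_EX_3]$ and to $[H_WX_2/H_WX_4]$.

(b) We have $G_E([U|V])=\Phi(G_E(U))$, where
\[
\Phi(G)_{ee'}=\sum_{w,w',n,s}V_{wens}\,G_{ww'}\,V_{w'e'ns}.
\]
The matrix of $\Phi$ is that of a column made of two mirror copies of $V$. Its operator
norm is therefore $\|V\|_{\infty,2}^2$, and so
\begin{equation}\label{eq:peel}
\|H_E[U|V]\|_F\le\|H_EU\|_F\,\|V\|_{\infty,2}^2 .
\end{equation}
Take $U=H_S[X_1/X_3]$ and $V=H_S[X_2/X_4]$. The left side of \eqref{eq:peel} is then
$\phi_{NW}(Y)^4$. By \eqref{eq:H} and Lemma~\ref{lem:chess},
\[
\|V\|_{\infty,2}^2=\|[X_2/X_4]\|_{\infty,4}^4\le\|X_2\|_{\infty,4}^4\|X_4\|_{\infty,4}^4 .
\]
Also $H_EU=H_S[H_EX_1/H_EX_3]$, so the vertical version of \eqref{eq:peel} gives
\[
\|H_EU\|_F\le\|H_SH_EX_1\|_F\,\|H_EX_3\|_{2,\infty}^2
=\phi_{NW}(X_1)^4\,\|X_3\|_{4,\infty}^4 .
\]

(c) Take $c=NW$. A projection on the $W$ or $N$ leg of $X$ acts on $H_SH_EX$ by
orthogonal projections on its legs. A projection $P$ on the $E$ leg replaces
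$G=G_E(H_SX)$ by $(P\otimes P)G(P\otimes P)$. Neither operation increases the Euclidean
norm. The $S$ leg is symmetric to the $E$ leg.
\end{proof}

\section{Renormalization Algorithm}\label{sec:alg}

\subsection{Blocks and their tensors}

If $n<4w_0$ we compute $\mathcal S$ by enumeration. Otherwise choose $J\ge2$ with
$w_02^J\le n<w_02^{J+1}$, and bisect $[0,n]$ repeatedly at integer points, as evenly as
possible. After $J-j$ rounds, all intervals have lengths between $w_02^j$ and
$w_02^{j+1}$. A product of two such intervals is a \emph{block of level $j$}. We use
levels $0$ to $J-2$, so the top level is a $4\times4$ array. A \emph{corner block} is one
that meets two walls. When $\bc=\per$ there are no walls.

Let $B$ be a block of level $0$. Its tensor $T_B$ has a trivial leg on each wall side. On
any other side, the leg is indexed by the $0/1$ assignments to the vertices of that side.
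An entry of $T_B$ is the total weight of the independent sets of $B$ that agree with the
four indices and with the pattern on the walls. The activity is $\lambda$ in the interior
of $B$, $\lambda^{1/2}$ in the interior of a side, $\lambda^{1/4}$ at a corner, and $1$
on the walls. Each factor $f_v$ is included in exactly one block that contains $v$.

At higher levels, $T_B$ is obtained by gluing the tensors of the four children of $B$.
At every level, the contraction of the whole array is $\mathcal S$.

\subsection{The algorithm}

Fix an integer $\chi\geq2^{2w_0+1}$. At level $0$, set $X_B=T_B$. For $j=1,\dots,J-2$, do
the following.
\begin{enumerate}
\item For each block $B$ of level $j$, glue the tensors $X_{B_i}$ of its four children to
form $Y_B$.
\item For each side shared by two blocks, take the Gram matrices of the two tensors on
that leg. Normalize each nonzero one to have trace $1$, and let $G$ be their sum. Choose
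an orthogonal projection $P$ of rank at most $\chi$ with
\begin{equation}\label{eq:choice}
\|(I-P)G(I-P)\|_\op\le4/\chi .
\end{equation}
The top $\chi$ eigenvectors of $G$ achieve $2/\chi$, since $\Tr G\le2$.
\item Let $X_B$ be $Y_B$ with the chosen projections applied to its legs.
\end{enumerate}
Finally, output the contraction of the $4\times4$ array at the top level.

The two tensors on a side are stored using the same orthonormal basis of the range of
$P$. So their legs have dimension at most $\chi$, and the algorithm performs
$n^2\chi^{O(1)}$ arithmetic operations. In the analysis we regard $X_B$ as a tensor on
the same leg spaces as $T_B$. This isometric embedding changes neither contractions nor
norms.

\subsection{Proof of Theorem~\ref{thm:main}}

For a block $B$, let $\nu(B)=\kappa^{\mathrm{area}(B)}\beta^{\mathrm{wall}(B)}$, where
$\mathrm{wall}(B)$ is the total length of its wall sides. The function $\nu$ is
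multiplicative under gluing, and rescaling a tensor does not affect the projections. For
the analysis we may therefore divide $T_B$, $X_B$ and $Y_B$ by $\nu(B)$. The algorithm
itself needs neither $\kappa$ nor $\beta$.

We use a norm adapted to the walls. Put $\|\cdot\|_B=\|\cdot\|_{k,l}$, where $k=\infty$
if $B$ meets a horizontal wall and $k=4$ otherwise, and where $l=\infty$ if $B$ meets a
vertical wall and $l=4$ otherwise. A child meets only walls that its parent meets. So, by
Lemma~\ref{lem:chess}, whenever $Y$ is glued from tensors $U_i$ on the children $B_i$ of
$B$,
\begin{equation}\label{eq:holder}
\|Y\|_B\le\prod_{i=1}^4\|U_i\|_{B_i}.
\end{equation}
Similarly, the contraction of a top-level array $(U_B)$ is at most $\prod_B\|U_B\|_B$ in
absolute value. For the torus this is Lemma~\ref{lem:chess}. For the box, glue the array
into one tensor with trivial legs and use $\|\cdot\|_{\infty,\infty}$.

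\begin{lemma}\label{lem:exact}
There is an absolute constant $K\ge2$ such that, after normalization, $\|T_B\|_B\le K-1$
for every block $B$ other than a corner block.
\end{lemma}

\begin{proof}
Since $|f_v|\le1$ and all other weights are nonnegative, we may assume $f_v\equiv1$. Let
$B$ have width $a$ and height $a'$, so that $1/2\le a/a'\le2$.

If $B$ meets no wall, the reflected $4\times4$ array is the hard-core model on the
$4a\times4a'$ torus. Before normalization, Lemma~\ref{lem:torus} gives
\[
\|T_B\|_{4,4}=Z(4a,4a')^{1/16}\le2\kappa^{aa'} .
\]

If $B$ meets a vertical wall, the reflected $4\times l$ array consists of two cylinders
of width $2a$ and circumference $la'$. Their walls carry the pattern $\bc$, because
reflections in lattice lines preserve parity. Before normalization, Lemma~\ref{lem:strip}
gives
\[
\|T_B\|_{4,\infty}=e^{a'g(2a)/2}\le e^{C_1}\kappa^{aa'}\beta^{a'} .
\]
A horizontal wall is symmetric.
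\end{proof}

Blocks of level $0$ have bounded size. Hence there is an $A=Q^{O(1)}$, with $A\ge1$, that
bounds all their normalized Euclidean norms. Put
\[
\eta=6\chi^{-1/4}A^4K^{12J},\qquad e_j=(5K^3)^j\eta .
\]
Call a corner $c$ of a block \emph{admissible} if every wall side of the block contains
$c$.

\begin{lemma}\label{lem:induct}
Suppose $e_J\le1$. Then the following hold for every block $B$ of level $j$.
\begin{enumerate}
\item[(i)] $\phi_c(X_B)\le AK^{3j}$ for every admissible corner $c$.
\item[(ii)] The error $\|X_B-T_B\|_B$ is at most $AK^{3j}e_j$ if $B$ is a corner block,
and at most $e_j$ otherwise.
\item[(iii)] Both $\|X_B\|_B$ and $\|T_B\|_B$ are at most $AK^{3j}$ if $B$ is a corner
block, and at most $K$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
We first note that (i) and (ii) imply (iii). Away from the corners this follows from
Lemma~\ref{lem:exact}. For a corner block, the bound on $X_B$ follows from (i) and
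\eqref{eq:sandwich}. The bound on $T_B$ follows by iterating \eqref{eq:holder}, since
exactly one child of a corner block is a corner block.

At level $0$, (i) follows from \eqref{eq:sandwich} and (ii) is trivial. Assume the lemma
at level $j$. Let $B$ have level $j+1$ and children $B_1,\dots,B_4$, numbered as in
Lemma~\ref{lem:corner}.

For (i), suppose by symmetry that $NW$ is admissible for $B$. Then it is admissible for
$B_1$. The blocks $B_2$ and $B_4$ meet no vertical wall, and $B_3$ meets no horizontal
wall. So none of these three is a corner block, and each of the three norms in
Lemma~\ref{lem:corner}(b) is at most $\|X_{B_i}\|_{B_i}\le K$. Parts (b) and (c) of that
lemma give
\[
\phi_{NW}(X_B)\le\phi_{NW}(Y_B)\le AK^{3j+3}.
\]

For (ii), observe that the outer corner of each child is admissible for that child.
Lemma~\ref{lem:corner}(a) then gives $\|Y_B\|_F\le A^4K^{12j}$. By \eqref{eq:choice}, the
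projections satisfy the hypothesis of Lemma~\ref{lem:trunc}. Hence
\[
\|X_B-Y_B\|_B\le\|X_B-Y_B\|_{4,4}\le\eta .
\]
To compare $Y_B$ with $T_B$, replace the four children one at a time and use
\eqref{eq:holder}. If $B$ is not a corner block, the total error is at most
$4K^3e_j+\eta\le e_{j+1}$. If $B$ is a corner block, it is at most
$4AK^{3j+3}e_j+\eta\le AK^{3j+3}e_{j+1}$.
\end{proof}

Now replace the sixteen top-level tensors one at a time. At most four of them belong to
corner blocks. So the normalized error of the output is at most
\[
16\,(AK^{3J})^4K^{12}e_J\le(nQ)^{O(1)}\chi^{-1/4},
\]
where we used $2^J\le n$. By Lemmas~\ref{lem:torus} and~\ref{lem:box}, the normalized
value of $Z_n^\bc$ is at least $Q^{-O(1)}$. A choice $\chi=(nQ/\eps)^{O(1)}$ therefore
ensures that $e_J\le1$ and that the error is at most $\eps Z_n^\bc/4$.

It remains to bound the bit complexity. First replace $\lambda$ by the fourth power of a
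rational, at relative distance $O(\eps/n^2)$. With a small enough constant this changes
every weight by a factor $1\pm\eps/4$, and it makes the level $0$ tensors rational. The
slack in \eqref{eq:choice} lets us use an eigendecomposition of $G$ with backward error
$\chi^{-O(1)}$, which is computable in polynomial time. The resulting basis can be
replaced by a nearby rational orthonormal basis with $\chi^{O(1)}$ bits, by writing it as
a product of Householder reflections and rounding their defining vectors. All other
arithmetic is exact. With one common denominator per tensor, each level multiplies the
bit length by at most four and adds $\chi^{O(1)}$. Since $4^J\le n^2$, all numbers have
polynomial length. This proves Theorem~\ref{thm:main}. \qed

\section{Certifying Weak Spatial Mixing}\label{sec:cert}

The following criterion is a standard block argument for disagreement percolation. Its
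point is that it involves only $\delta_L$, which Theorem~\ref{thm:main} computes.

\begin{lemma}\label{lem:criterion}
If $L\delta_L\le10^{-8}$, then $\delta_R\le(4/5)^{\lfloor R/2L\rfloor}$ for all $R$.
\end{lemma}

\begin{proof}
Sample $\sigma$ and $\sigma'$ independently in $[-R,R]^2$, with the even and the odd
boundary condition respectively. Call a vertex \emph{open} if it is $+$ in $\sigma$ and
$-$ in $\sigma'$. By (S3), the pairs in which the disagreement component of the origin
misses the boundary contribute zero to $\delta_R$. So $\delta_R$ is the probability that
an open path joins the origin to the boundary \cite{BS}.

Let $v$ be a vertex with $v+[-L,L]^2\subset[-R,R]^2$. Condition on both configurations
outside the interior of $v+[-L,L]^2$. By (S1) and (S2), the probability of an open path
from $v$ to the boundary of this box is at most $\delta_L$.

Cover the plane by closed squares of side $2L$ centered on $2L\Z^2$. Call a square
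\emph{bad} if one of its $8L$ boundary vertices $v$ has such a path. This event is
determined within the concentric square of side $4L$. Given everything outside that
square, its probability is at most $8L\delta_L<5^{-9}$.

Put $k=\lfloor R/2L\rfloor$. An open path from the origin to the boundary yields a chain
of $k$ distinct bad squares that starts at the central square, with consecutive squares
sharing a side. There are at most $4^k$ chains. Each contains at least $k/9$ squares
whose centers are congruent modulo $6L$, and their enlarged squares are disjoint.
Therefore $\delta_R\le4^k5^{-k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
We have $\delta_R\le\lambda/(1+\lambda)<1$ for $R\ge1$. So the conclusion of
Lemma~\ref{lem:criterion} implies WSM, with $\xi$ bounded in terms of $L$ and
$\lambda^*$. The derivative of a marginal with respect to $\log\lambda$ is a covariance
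with $|\sigma|$. Hence $|d\delta_L/d\lambda|\le18L^2$ for $\lambda\ge1$.

For $L=1,2,4,\dots$, take a mesh in $[1,\lambda^*]$ of spacing at most $10^{-10}L^{-3}$.
At each mesh point, use Theorem~\ref{thm:main} to estimate $L\delta_L$ to within
$10^{-9}$. Halt if every estimate is at most $5\cdot10^{-9}$. If the algorithm halts,
then $L\delta_L\le10^{-8}$ on the whole interval, so WSM holds there.

Conversely, suppose WSM holds on the interval. Each $\lambda$ in it has an $L$ with
$L\delta_L<10^{-8}$, and this inequality persists in a neighborhood of $\lambda$. By
Lemma~\ref{lem:criterion} and compactness, $\xi^*$ is finite. The algorithm halts once
$Le^{-L/\xi^*}\le4\cdot10^{-9}$, which happens for some $L=O(\xi^*\log(2\xi^*))$.
\end{proof}

\section{Proof of the Crossing Estimate}\label{sec:cross}

Replace each vertex by the unit square centered on it, called a \emph{cell}. In this
section we use coordinates in which the corners of cells are the integer points, and
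distances are in $\ell_\infty$. A measure is \emph{Gibbs in} a rectangle if its
conditional law there, given the other cells, is the hard-core law.

Draw every unit segment that separates a $+$ cell from a $-$ cell. Where four segments
meet, join the two segments of each $-$ cell and round the corner. The resulting disjoint
simple curves are the \emph{interfaces}. No $+$ path or $-$ path crosses an interface.
An \emph{arc} of a rectangle $R$ is a piece of interface that has both ends on
$\partial R$ and otherwise lies in the interior of $R$. The $-$ cells alongside an arc
belong to a single $-$ cluster of $R$.

\subsection{Symmetric quadrilaterals}

Divide $\partial R$ at integer points into four consecutive parts $A,B,A',B'$. We call
$(R,A,A')$ a \emph{symmetric quadrilateral} if some isometry of $R$ that exchanges even
and odd cells maps $A\cup A'$ onto $B\cup B'$. We need two types, together with their
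rotations and mirror images.
\begin{enumerate}
\item[(Q1)] $R$ is a square of even side, and $A,A'$ are opposite sides. The isometry is
the rotation by $\pi/2$ about the center.
\item[(Q2)] $R$ has even width, $A$ is the left half of the bottom side, and $A'$ is the
right side together with the right half of the top. The isometry is the reflection in the
vertical middle line.
\end{enumerate}

\begin{lemma}\label{lem:quad}
Let $(R,A,A')$ be a symmetric quadrilateral. Under any measure that is Gibbs in $R$, the
expected number of arcs from the interior of $A$ to the interior of $A'$ is at most $4$.
\end{lemma}

\begin{proof}
Say that a cell \emph{touches} a part of $\partial R$ if one of its sides lies in that
part. Let $\rho$ be the Gibbs measure in $R$ with sign $-$ on the outside cells along
$A\cup A'$ and sign $+$ on those along $B\cup B'$. By (S2), a $-$ path from $A$ to $A'$
and a $+$ path from $B$ to $B'$ are equally likely under $\rho$. They cannot both occur,
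so each has probability at most $1/2$.

Call a $-$ cluster of $R$ \emph{isolated} if it touches $A$ and $A'$ but not $B\cup B'$.
Condition on the outside of $R$, and reveal cells one at a time. Whenever a $-$ cell is
found, reveal its whole cluster and all neighbors of that cluster. Begin with all cells
that touch $B\cup B'$.

From then on, between steps, the unrevealed set $U$ has only $+$ neighbors in $R$, and
its other neighbors lie along $A\cup A'$. By (S1), the conditional law on $U$ dominates
the marginal of $\rho$. So $U$ contains a further isolated cluster with conditional
probability at most $1/2$. Thus there are at least $i$ isolated clusters with probability
at most $2^{-i}$, and their expected number is at most $1$.

The arcs from $A$ to $A'$ are disjoint, so they are linearly ordered. Each one except the
first and the last runs alongside a $-$ cluster that lies between those two, and that
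cluster is isolated. A cluster runs alongside at most two of these arcs. The expected
number of arcs is therefore at most $2+2\cdot1$.
\end{proof}

\subsection{The number of long interfaces}

For an integer point $z$, let $N(z,h)$ be the largest number of pieces of interface, no
two sharing a segment, each of which runs from distance at most $h$ from $z$ to distance
at least $3h$ from $z$. The next lemma rests on a dichotomy: a long interface either
crosses a symmetric quadrilateral, or it oscillates many times at a comparable scale.

\begin{lemma}\label{lem:few}
There is an absolute constant $M$ such that $\mathbb E\,N(z,h)\le M$ whenever $h$ is a
power of two and the measure is Gibbs in $z+[-10h,10h]^2$.
\end{lemma}

\begin{proof}
Let $m(h)$ be the supremum of this expectation over all $z$, all $\lambda$ and all such
measures. Counting segments gives $m(h)\le100h^2$. Put $k=2^{12}$. It suffices to show
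that
\begin{equation}\label{eq:rec}
m(h)\le O(1)+\tfrac12\,m(h/4)\qquad\text{for }h\ge k .
\end{equation}

Let $u=h/k$, and take $z$ as the origin. Stop each of the $N(z,h)$ pieces when it first
reaches distance $3h$. Consider a piece that ends on the line $y=3h$; the other three
sides are treated in the same way. Let $\gamma$ be the part of it after its last visit to
the line $y=h$. Shift the coordinates vertically by $h$ and horizontally by a multiple of
$u$, so that $\gamma$ starts at $(x_0,0)$ with $|x_0|<u$. Then $\gamma$ stays in $y>0$
after its start, and it ends on first reaching $y=2h$.

For the $k/8$ values $r=h/2+4ui$ with $0\le i<k/8$, consider the rectangles
\[
R_r=[-r,\,r+2u]\times[0,2h],\qquad R'_r=[-r-4u,\,r+2u]\times[0,2h].
\]
They are nested as $R_r\subset R'_r\subset R_{r+4u}$, and they all lie in the square
$[-h,h]\times[0,2h]$. The start of $\gamma$ is inside the left half of the bottom of
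$R_r$, and inside the right half of the bottom of $R'_r$. Follow $\gamma$ until it next
meets the boundary of each rectangle. There are three cases.
\begin{enumerate}
\item For some rectangle this happens on the top. Then $\gamma$ is an arc of the square
from bottom to top, which is a crossing of type (Q1).
\item It happens on the right side of some $R_r$, or on the left side of some $R'_r$.
Then an initial part of $\gamma$ is an arc of type (Q2) or of its mirror image.
\item It happens on the left side of every $R_r$ and on the right side of every $R'_r$.
By the nesting, $\gamma$ then contains $k/8$ pieces without common segments, one from
$x=-r$ to $x=r+2u$ for each $r$. The ends of each piece are at distance at least $h$.
\end{enumerate}

The first two cases involve a fixed family of $O(k^2)$ symmetric quadrilaterals, all
within distance $4h$ of $z$, and distinct pieces give distinct arcs. By
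Lemma~\ref{lem:quad}, these cases contribute $O(k^2)=O(1)$ to $\mathbb E\,N(z,h)$.

For the third case, consider the $169$ points $z'$ of $z+(h/2)\Z^2$ within distance $3h$
of $z$. Each of the $k/8$ pieces starts within distance $h/4$ of one such $z'$, and ends
at distance at least $3h/4$ from it. The third case therefore contributes at most
\[
\frac8k\sum_{z'}\mathbb E\,N(z',h/4)\le\frac{8\cdot169}{2^{12}}\,m(h/4)
\le\tfrac12\,m(h/4).
\]
Here the measure is Gibbs in the required square around each $z'$, since
$3h+10h/4\le10h$. This proves \eqref{eq:rec}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cross}}

Let $k'\ge\max(2,4M)$ be a power of two, and put $h_0=2k'$. Divide row $0$ into intervals
$I$ of $u=h/k'$ cells; note that $u$ is even. Let $V^\pm(I)$ be the event that a $\pm$
path within rows $0,\dots,4h$ joins $I$ to row $4h$. The probability $p=\Pr(V^-(I))$ is
the same for all these intervals. We show that $p\le3/4$.

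Let $I'$ be $I$ shifted one step to the right. By (S2), $p$ is the probability of
$V^+(I')$ under the shifted boundary pattern. The free pattern is unchanged by the shift.
The even pattern becomes the odd one, which can only lower the probability of this
increasing event. In both cases $\Pr(V^+(I'))\ge p$. Hence $V^-(I)\cap V^+(I')$ has
probability at least $2p-1$.

Let $z$ be the lower left corner of one of the intervals. Among the $k'$ intervals to the
right of $z$ that lie within distance $h$, take the first, the third, and so on. This
gives $k'/2$ intervals for which the sets $I\cup I'$ are disjoint and within distance $h$
of $z$.

Suppose $V^-(I)\cap V^+(I')$ occurs for one of them, and let
$R=z+[-4h,4h]\times[0,4h]$. Each of the two paths joins the bottom of $R$ to one of its
other sides. Their starting cells have opposite signs, so an odd number of arc endpoints
lie on the bottom of $R$ between these cells. An arc from this stretch cannot end
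elsewhere on the bottom, because it would cut off one of the paths. So some arc runs from
this stretch to distance $4h$ from $z$.

Different intervals give different arcs. By Lemma~\ref{lem:few},
\[
(2p-1)\,k'/2\le\mathbb E\,N(z,h)\le M ,
\]
and therefore $p\le3/4$. The complements of the $\ell/u$ events $V^-(I)$ are increasing.
By the FKG inequality, they all occur with probability at least $4^{-k'\ell/h}$. \qed

\section{Conclusions}

The barrier found in \cite{VVY} comes from boundary conditions on the self-avoiding walk
tree that do not arise on the lattice. By working with blocks of the lattice itself, we
can count on the grid at every activity and certify WSM up to its true threshold. The
analysis never needs to know which phase the model is in.

Two questions remain open. We have not shown that the model has a single critical
activity, so the WSM threshold in Theorem~\ref{thm:cert} is only conjecturally the unique
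transition point. Also, our finite-size bounds rely on the symmetries of the full
lattice. A deterministic $\fptas$ for all subgraphs of $\Z^2$ at all activities would
need a substitute for those symmetries.

\end{document}
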